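\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Kb}{\overline K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fb}{\mathfrak b}
\newcommand{\nt}{\mathfrak n_{\mathrm{tame}}}
\newcommand{\nw}{\mathfrak n_{\mathrm{wild}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Jac}{Jac}
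\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Conductor exponents for hyperelliptic curves at even places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a cluster picture formula for the conductor exponent of an arbitrary hyperelliptic curve $y^2=f(x)$ over an arbitrary $2$-adic field. The picture is drawn on the roots of $f$ together with the zeros of a single higher derivative of $\sqrt f$, the latter counted with negative weight. As in odd residue characteristic, the wild part of the conductor is a sum of discriminant terms and the tame part is a count of orbits. We also determine the whole character of inertia on the Tate module. The same formulae hold for $y^p=f(x)$ in residue characteristic $p$. They yield the wild conductor of $y^n=f(x)$ when $p$ divides $n$ exactly once, and that of non-cyclic trigonal curves at $2$.
\end{abstract}

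\maketitle
\tableofcontents

\section{Introduction}

The conductor of a curve over a number field is assembled from local exponents $\mathfrak n=\nt+\nw$, one for each finite place. For a hyperelliptic curve $y^2=f(x)$ and a place of odd residue characteristic, Dokchitser, Dokchitser, Maistret and Morgan \cite{DDMM} express both summands in terms of the roots of $f$. The tame part is read from the cluster picture, which records the distances between the roots. The wild part is given by the discriminants of the fields that the roots generate. Azon, Curc\'o-Iranzo, Khawaja, Maistret and Mocanu \cite{ACKMM} applied these formulae to the Frey curves of Darmon's program, and had to leave out the places above $2$.

At those places the cluster picture of $f$ is not enough. A component of positive genus in the semistable reduction may lie over a disc that contains no root of $f$. Moreover, wild inertia may act on such a component through a large non-abelian $2$-group.

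In this paper we deal with both difficulties, for every genus and every $2$-adic field. First we add to the picture the zeros of the $N$-th derivative of $\sqrt f$, where $N$ is any power of $2$ exceeding $\frac12\deg f$. Counting points in the enlarged picture then gives the components and all their ramification data. Next we show that an element of wild inertia which acts on a component non-trivially modulo the hyperelliptic involution receives no contribution to its trace from that component. Only quadratic characters remain, and their conductors are field discriminants. The argument works for every prime $p$, so we present it for $y^p=f(x)$ in residue characteristic $p$.

\subsection{Setup}

\begin{notation}\label{not:main}
Let $p$ be a prime and let $K/\Q_p$ be a finite extension containing the group $\mu_p$ of $p$-th roots of unity. This is no condition when $p=2$; for odd $p$ see Remark~\ref{rem:zeta}. Let $v$ be the valuation on $\Kb$ with $v(K^\times)=\Z$. Fix $\lambda\in K$ with $\lambda^{p-1}=-p$. Let $C/K$ be the smooth projective curve, of genus $g$, given by
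\[
y^p=f(x)=c\prod_{\gamma\in\cR}(x-\gamma)^{e_\gamma},\qquad f\in K[x],\quad \cR\neq\emptyset,\quad 1\le e_\gamma\le p-1 .
\]
Put $b_\infty=1$ if $p\mid\deg f$ and $b_\infty=0$ otherwise. Fix a power $N\ge1$ of $p$ with $N>\deg(f)/p$, and define $c_i\in K(x)$ by
\[
\left(\frac{f(x+T)}{f(x)}\right)^{1/p}=\sum_{i\ge0}c_i(x)\,T^i,\qquad c_0=1 .
\]
\end{notation}

Thus $c_N=y^{(N)}/(N!\,y)$. This function has a pole of order exactly $N$ at each point of $\cR$, and no other pole in $\Kb$.

\begin{definition}[Charged cluster picture]
Let $\cZ\subset\Kb$ be the set of zeros of $c_N$. A point $\gamma\in\cR$ has \emph{charge} $q(\gamma)=1$, and a zero $\gamma\in\cZ$ of multiplicity $m$ has charge $q(\gamma)=-m/N$. For $S\subset\Kb$ we write $q(S)$ for the total charge in $S$. The \emph{charged cluster picture} of $C$ is the cluster picture of $\cR\cup\cZ$, labelled with these charges.
\end{definition}

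\begin{example}\label{ex:small}
Let $p=2$ and $f_j=f^{(j)}/j!$. Then
\[
8f^2c_2=4ff_2-f_1^2,\qquad
128f^4c_4=64f^3f_4-16f^2(2f_1f_3+f_2^2)+24ff_1^2f_2-5f_1^4 .
\]
For a monic cubic the first expression is the $3$-division polynomial. The second serves for all curves of genus $2$.
\end{example}

A \emph{disc} is a set $D=D(z,d)=\{x\in\Kb: v(x-z)\ge d\}$ with $d\in\Q$, and $d_D=d$ is its depth. Its \emph{classes} are the sets $\{x: v(x-z')>d\}$ with $z'\in D$. We write $v_D$ for the valuation on $\Kb(x)$ which extends $v$ and satisfies $v_D(x-\gamma)=\min\{d,v(z-\gamma)\}$ for $\gamma\in\Kb$.

\begin{definition}[Critical discs]\label{def:crit}
For a disc $D$, put
\[
\tau(D)=\frac{v(\lambda)-v_D(c_N)}{N}-d_D,\qquad
m_D=\max\{0,-q(D)\}+\sum_{q(\fb)>1}q(\fb),
\]
where $\fb$ runs over the classes of $D$. We call $D$ \emph{critical} if $\tau(D)=0$ and $m_D>0$. A critical disc is \emph{toric} if $q(D)\ge1$. We put $b_D=1$ if $D$ is toric and $b_D=0$ otherwise.
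\end{definition}

The function $\tau$ is read from the picture. It equals $p\,v(\lambda)$ on small discs around a root of $f$, and as the depth increases it changes at the rate $q(D)-1$. There are finitely many critical discs (Lemma~\ref{lem:tau}).

\begin{definition}[Fields attached to a disc]\label{def:fields}
Let $D$ be a disc with $\tau(D)\le0$. Choose $z\in D$ whose class contains no root of $f$, and $y_0$ with $y_0^p=f(z)$. Let $K_D\subset K(z)$ be the field of definition of the class of $z$, so that $G_{K_D}=\{\sigma\in G_K: v(\sigma z-z)>d_D\}$. For $\sigma\in G_{K_D}$, let $\eps_D(\sigma)$ be the unique element of $\mu_p$ with
\begin{equation}\label{eq:eps}
v\Big(\frac{\sigma y_0}{y_0}-\eps_D(\sigma)\sum_{i<N}c_i(z)(\sigma z-z)^i\Big)>v(\lambda).
\end{equation}
By Lemma~\ref{lem:eps} this defines a character of $G_{K_D}$. Let $L_D\subset K(z,y_0)$ be the extension of $K_D$ that it cuts out.
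\end{definition}

\subsection{Main results}

For a finite extension $F/K$ with discriminant $\Delta_{F/K}$ and residue degree $f_{F/K}$, put
\[
s(F)=\frac{v(\Delta_{F/K})-[F:K]+f_{F/K}}{[F:K]} .
\]
In this notation, the formula of \cite{DDMM} for a hyperelliptic curve at an odd place reads $\nw=\sum_{\gamma\in\cR}s(K(\gamma))$. The case $p=2$ of the following theorem is its counterpart at even places.

\begin{theorem}[Wild part]\label{thm:wild}
For every curve $C/K$ as in Notation~\ref{not:main},
\[
\nw(C/K)=\sum_{D\ \mathrm{critical}}m_D\big(p\,s(L_D)-s(K_D)\big)\;-\;2p\,b_\infty\,s\big(K(c^{1/p})\big).
\]
\end{theorem}

The tame part needs a little more notation. Let $D$ be critical, and let $I_D$ be its stabiliser in the inertia group $I_K$. The group of permutations of the classes of $D$ induced by $I_D$ has order $a_Dn_D$, where $a_D$ is a power of $p$ and $p\nmid n_D$ (see Remark~\ref{rem:an}). Put $o_D=0$ if $a_Dn_D$ divides the number of classes of charge $>1$, and $o_D=1$ otherwise. Set
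\[
\kappa_D=\frac{m_D}{a_Dn_D}+\Big(1-\frac1{n_D}\Big)(b_D+o_D-1).
\]
If $D$ is toric, choose a disc $D^+\supsetneq D$ containing no further point of $\cR\cup\cZ$. It satisfies $\tau(D^+)\le0$. Finally, let
\[
U=\{D\text{ critical}: L_D/K_D\text{ is unramified}\},\qquad
W=\{D\text{ toric}: L_{D^+}/K_{D^+}\text{ is unramified}\}.
\]

\begin{theorem}[Tame part]\label{thm:tame}
Let $\eta=b_\infty$ if $K(c^{1/p})/K$ is unramified, and $\eta=0$ otherwise. Then
\[
\nt(C/K)=2g-(p-1)\Big(\sum_{D\in U/I_K}\kappa_D-\#(W/I_K)-\eta\Big).
\]
\end{theorem}

Both theorems come from a description of the action of inertia on $V_\ell(C)=T_\ell(\Jac C)\otimes\Q_\ell$, where $\ell\ne p$. For $\zeta\in\mu_p$, put $\langle\zeta\rangle=p-1$ if $\zeta=1$ and $\langle\zeta\rangle=-1$ otherwise. When $p=2$ this is just $\zeta$.

\begin{theorem}[Character of inertia]\label{thm:trace}
For every $\sigma\in I_K$,
\[
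\Tr\big(\sigma\mid V_\ell(C)\big)=\sum_{\substack{D\ \mathrm{critical}\\ \sigma D=D}}t_D(\sigma)\;-\;2b_\infty\Big\langle\frac{\sigma(c^{1/p})}{c^{1/p}}\Big\rangle,
\]
where
\[
t_D(\sigma)=\begin{cases}
m_D\,\langle\eps_D(\sigma)\rangle&\text{if $\sigma$ fixes every class of $D$},\\
0&\text{if $\sigma$ fixes no class of $D$},\\
(b_D+o-1)\,\langle\eps_D(\sigma^n)\rangle&\text{if $\sigma$ fixes exactly one class $\fb$ of $D$}.
\end{cases}
\]
In the last case $n$ is the order of $\sigma$ on the classes, and $o$ is $1$ if $q(\fb)>1$ and $0$ otherwise. Moreover, the potential toric rank of $\Jac C$ is $(p-1)(\sum_Db_D-b_\infty)$.
\end{theorem}

In Section~\ref{sec:other} we deduce the wild conductor of $y^n=f(x)$ when $p$ divides $n$ exactly once. We also deduce the wild conductor at $2$ of every non-cyclic triple cover of $\PP^1$.

\begin{remark}
The method does not reach covers of degree divisible by $p^2$. We also do not give formulae for root numbers or Tamagawa numbers.
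\end{remark}

\subsection{Related work}

The semistable reduction of $y^p=f(x)$ at $p$ has been studied extensively. For an equidistant branch locus, Matignon \cite{Mat} and Lehr--Matignon \cite{LM} construct a polynomial whose roots locate the components of positive genus. The decomposition in Lemma~\ref{lem:decomp} goes back to their work. Arzdorf--Wewers \cite{AW} treat general $p$-cyclic covers of discs. The closest work to ours is that of Fiore--Yelton \cite{FY}, who find the components for any hyperelliptic curve at $2$ from the even clusters and the roots of an auxiliary polynomial. See also Gehrunger--Pink \cite{GP}, and Dokchitser--Morgan \cite{DM} for ordinary reduction. The idea of enlarging the set of roots is therefore not new.

Up to normalisation, $\max\{0,\tau\}$ is the different function of Cohen--Temkin--Trushin \cite{CTT}. Its relation to radii of convergence, and hence to the growth of $c_i$ as $i\to\infty$, is well known (see \cite{Ked}). What we need is that one coefficient of bounded index gives it exactly (Proposition~\ref{prop:key}).

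As for conductors, Bouw--Wewers \cite{BW} express them through the genera of the quotients of the semistable reduction by the higher ramification groups. This requires a Galois extension over which the curve is semistable, together with its action on the special fibre. Dokchitser--Doris \cite{DD} compute the conductor at $2$ in genus $2$ from the $3$-torsion of the Jacobian. Spencer \cite{Spe} gives a formula for the wild conductor of simply branched covers of $\PP^1$ whose degree is less than the residue characteristic. Frey curves have been treated at $2$ by methods specific to them \cite{BCDF,Azo}. We know of no earlier formula of the type of \cite{DDMM} that is valid for all hyperelliptic curves at even places.

\subsection{Overview}

Section~\ref{sec:back} collects background material and two lemmas on $p$-th roots of polynomials. Section~\ref{sec:pictures} describes the reduction of $C$ above a disc in terms of charges. Section~\ref{sec:cond} proves the three theorems. Section~\ref{sec:other} contains two examples and the applications to other curves.

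\section{Notation and Background}\label{sec:back}

\subsection{Notation}

We keep Notation~\ref{not:main}. We write $G_F$ for the absolute Galois group of a field $F$, and $k$ for the residue field of $\Kb$. A bar denotes reduction modulo the maximal ideal. The group $\mu_p$ acts on $C$ by $y\mapsto\zeta y$, and this action commutes with $G_K$.

\subsection{Curves, Jacobians and conductors}

By definition, $\nt(C/K)=2g-\dim V_\ell(C)^{I_K}$, and $\nw(C/K)$ is the Swan conductor of $V_\ell(C)$.

Let $L/K$ be a finite Galois extension with uniformiser $\pi_L$, inertia group $G_0$ and wild inertia group $G_1$. Put $i(\sigma)=v_L(\sigma\pi_L-\pi_L)$. For any function $\phi$ on $G_1$, define
\[
\Sw(\phi)=\frac1{|G_0|}\sum_{1\ne\sigma\in G_1}(i(\sigma)-1)(\phi(1)-\phi(\sigma)).
\]
This is linear in $\phi$. If wild inertia acts on a representation of $G_K$ through $G_1$, with character $\phi$, then $\Sw(\phi)$ is the Swan conductor of that representation \cite[Chapter VI]{Ser}.

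For $K\subset F\subset L$, let $\mathbf 1_F$ be the indicator function of $G_1\cap\Gal(L/F)$. The character of $\mathrm{Ind}_{G_F}^{G_K}1$ on $G_1$ is a sum of $[F:K]$ conjugates of $\mathbf 1_F$, and $i$ is invariant under conjugation. This induced representation has Artin conductor $v(\Delta_{F/K})$ and tame conductor $[F:K]-f_{F/K}$. Hence
\begin{equation}\label{eq:s}
\Sw(\mathbf 1_F)=s(F).
\end{equation}

We use the following standard description of the Tate module.

\begin{theorem}[{\cite[Expos\'e IX]{SGA}, \cite{DDM}}]\label{thm:groth}
Let $L/K$ be a finite Galois extension, and let $\mathcal Y$ be a semistable model of $C_L$ to which the Galois action extends. Let $\Upsilon$ be the dual graph of its geometric special fibre. Let $V_{\rm ab}=\bigoplus_YV_\ell(Y)$, where $Y$ runs over the normalised components. Then $V_\ell(C)$ has a $G_K$-stable filtration with graded pieces $H^1(\Upsilon,\Q_\ell)(1)$, $V_{\rm ab}$ and $H_1(\Upsilon,\Q_\ell)$. The first two pieces make up $V_\ell(C)^{I_L}$.
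\end{theorem}

Writing $H_1=H_1(\Upsilon,\Q_\ell)$, we get for $\sigma\in I_K$
\begin{equation}\label{eq:groth}
\begin{aligned}
\Tr(\sigma\mid V_\ell(C))&=\Tr(\sigma\mid V_{\rm ab})+2\Tr(\sigma\mid H_1),\\
\dim V_\ell(C)^{I_K}&=\dim V_{\rm ab}^{I_K}+\dim H_1^{I_K}.
\end{aligned}
\end{equation}
We also need the Lefschetz formula. If $\sigma\ne1$ is an automorphism of a connected smooth projective curve $Y/k$, then
\begin{equation}\label{eq:lef}
\Tr(\sigma\mid V_\ell(Y))=2-\sum_{\sigma Q=Q}i_Q(\sigma),
\end{equation}
where $i_Q(\sigma)=\mathrm{ord}_Q(\sigma^*t-t)$ for a local parameter $t$ at $Q$.

\subsection{Discs and cluster pictures}\label{sec:discs}

Let $D=D(z,d)$. Choose $\rho\in\Kb$ with $v(\rho)=d$ and put $X=(x-z)/\rho$. The residue field of $v_D$ is $k(X)$, the function field of a projective line $X_D$. The finite points of $X_D$ are the classes of $D$. For $\varphi\in\Kb(x)^\times$, let $\tilde\varphi\in k(X)^\times/k^\times$ be the reduction of a constant multiple of $\varphi$ of valuation $0$.

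For a point $P\in X_D$ and a rational number $t>0$, we define a nearby disc $D_P(t)$. If $P$ is a class, we fix $z'\in P$ and put $D_P(t)=D(z',d+t)$. We put $D_\infty(t)=D(z,d-t)$. For each $\varphi$ and all sufficiently small $t$,
\begin{equation}\label{eq:slope}
v_{D_P(t)}(\varphi)=v_D(\varphi)+t\cdot\mathrm{ord}_P\,\tilde\varphi ,
\end{equation}
and the reduction of $\varphi$ at $D_P(t)$ is a monomial of degree $\pm\mathrm{ord}_P\,\tilde\varphi$. It is enough to check this for linear $\varphi$, where it is clear.

\begin{lemma}\label{lem:tau}
For small $t>0$ and any class $\fb$ of $D$,
\[
\tau(D_\fb(t))=\tau(D)+(q(\fb)-1)t,\qquad \tau(D_\infty(t))=\tau(D)+(1-q(D))t .
\]
On sufficiently small discs around a root of $f$ we have $\tau=p\,v(\lambda)$. The set of critical discs is finite and $G_K$-stable.
\end{lemma}

\begin{proof}
The function $c_N$ is the coefficient of $T^N$ in $\prod_\gamma(1+T/(x-\gamma))^{e_\gamma/p}$. Its leading term at $\gamma\in\cR$ is therefore $\binom{e_\gamma/p}{N}(x-\gamma)^{-N}$. This binomial coefficient has valuation $-Nv(p)-v(N!)=-(Np-1)v(\lambda)$, which gives the value of $\tau$ near a root. Since $c_N$ is a constant multiple of $\prod_{\gamma\in\cR\cup\cZ}(x-\gamma)^{-Nq(\gamma)}$, we have
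\[
\tau(D(z,d))=\text{constant}-d+\sum_{\gamma\in\cR\cup\cZ}q(\gamma)\min\{d,v(z-\gamma)\},
\]
and the two slopes follow.

A critical disc has the form $D(\gamma,d)$, where $\gamma\in\cR\cup\cZ$ and $d$ is a zero of $d\mapsto\tau(D(\gamma,d))$ at which a one-sided derivative is non-zero. This function has finitely many affine pieces, so there are finitely many such $d$. Galois stability holds because $c_N\in K(x)$.
\end{proof}

An element $\sigma\in I_K$ which stabilises $D$ acts on $X_D$ by the reduction of the affine map
\[
X\mapsto\frac{\sigma\rho}{\rho}X+\frac{\sigma z-z}{\rho}.
\]
There are three possibilities. It may fix every class. It may be a translation of order $p$, and then it fixes no class. Otherwise it has order $n>1$ prime to $p$ and fixes exactly one class. Elements of wild inertia fall under the first two cases. We write $J_D\subset I_D$ for the subgroup that fixes every class. It has index prime to $p$ in the stabiliser of any one class.

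\begin{remark}\label{rem:an}
The number $n_D$ is the order of the character $\sigma\mapsto\overline{\sigma\rho/\rho}$ of $I_D$. So it is the prime-to-$p$ part of the denominator of $[I_K:I_D]\,d_D$. The number $a_D$ is the $p$-part of the length of any $I_D$-orbit of classes, that is, of $e_{K_D/K}/[I_K:I_D]$, where $e_{K_D/K}$ is the ramification index.
\end{remark}

\subsection{On $p$-th roots of polynomials}

Let $M\supset\Kb$ be an algebraically closed valued field with value group $\Q$ and valuation ring $\cO$. Call a power series over $M$ \emph{restricted} if the valuations of its coefficients tend to infinity. A restricted series over $\cO$ reduces to a polynomial. Call a polynomial \emph{$p$-free} if it contains no monomial $X^{pj}$ with $j\ge0$. Comparing degrees gives the following fact in characteristic $p$:
\begin{equation}\label{eq:pfree}
\text{if $P$ is a polynomial, $P(0)=0$ and $P^p-P$ is $p$-free, then $P=0$.}
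\end{equation}
The polynomial
\[
\Phi(w)=\frac{(1+\lambda w)^p-1}{\lambda^p}
\]
is monic and integral, and it reduces to $w^p-w$. Its linear coefficient is $-1$, so it has a compositional inverse $\Phi^{-1}\in w\,\cO[[w]]$.

\begin{lemma}\label{lem:decomp}
Let $u\in\cO[X]$ satisfy $u(0)=1$. Then $u=h^p+\lambda^pA$, where $h\in\cO[X]$, $h(0)=1$, $\deg h\le\deg(u)/p$, and $A\in M[X]$ is $p$-free.
\end{lemma}

\begin{proof}
Let $r=\lfloor\deg(u)/p\rfloor$ and $h=1+h_1X+\dots+h_rX^r$, with indeterminates $h_j$ of weight $j$. The coefficient $P_j$ of $X^{pj}$ in $h^p$ is homogeneous and congruent to $h_j^p$ modulo $p$. By Nakayama's lemma, the graded ring $\Z_{(p)}[h_1,\dots,h_r]/(P_1,\dots,P_r)$ vanishes in large weights. So $(P_1,\dots,P_r)$ is a finite endomorphism of affine $r$-space over $\Z_{(p)}$, and it is surjective for dimension reasons. The coefficients of $X^p,\dots,X^{pr}$ in $u$ thus have a preimage in $M^r$. This preimage is integral over $\cO$, so it lies in $\cO^r$.
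\end{proof}

\begin{lemma}\label{lem:root}
Let $u=h^p+\lambda^pA$ be as in Lemma~\ref{lem:decomp}, with $\deg u<pN$. Write $F=u^{1/p}=\sum F_iX^i$, with $F_0=1$.
\begin{enumerate}
\item If $A\in\cO[X]$, then $F=h(1+\lambda w)$ with $w=\Phi^{-1}(A/h^p)\in X\cO[[X]]$. In particular $F\in\cO[[X]]$, and $v(F_i)\ge v(\lambda)$ for $i\ge N$.
\item If $F\in\cO[[X]]$, then $A\in\cO[X]$.
\item Suppose that $u=h_1^p(1+\lambda^pB_1)$, where $h_1\in1+X\cO[[X]]$ is restricted with $\bar h_1=1$, and $B_1\in X\cO[[X]]$ has reduction $\beta X$ with $\beta\ne0$. Then $v(F_N)=v(\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This follows from the definition of $\Phi$, since $h$ is a unit of $\cO[[X]]$ and $\deg h<N$.

(2) Suppose that $A$ is not integral. As $A(0)=0$, there is $\theta$ with $v(\theta)>0$ such that $A(\theta X)$ is integral with non-zero reduction. By (1), applied to $u(\theta X)$, we have $(F/h)(\theta X)=1+\lambda w$ with $w\in X\cO[[X]]$. Since $h(\theta X)$ reduces to $1$, we get $\bar w^p-\bar w=\overline{A(\theta X)}\neq0$. Now $F/h$ is integral, so $w$ is restricted and $\bar w$ is a polynomial. This contradicts \eqref{eq:pfree}.

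(3) We have $F=h_1(1+\lambda w_1)$ with $w_1=\Phi^{-1}(B_1)$, and
\[
\bar w_1=-\sum_{j\ge0}(\beta X)^{p^j}.
\]
So $F$ is integral. By (2) and (1), we also have $F=h(1+\lambda w)$. Here $\bar h=1$, because $\bar h^p=\bar u=1$. The series $hw-h_1w_1=(h_1-h)/\lambda$ is integral and restricted, so $P=\bar w-\bar w_1$ is a polynomial. It satisfies $P(0)=0$ and $P^p-P=\bar A-\beta X$. By \eqref{eq:pfree}, $\bar w=\bar w_1$. As $\deg h<N$, the element $F_N/\lambda$ is the coefficient of $X^N$ in $hw$. It reduces to $-\beta^N\ne0$.
\end{proof}

\section{Cluster pictures in residue characteristic $p$}\label{sec:pictures}

\subsection{The function $\tau$}

\begin{proposition}\label{prop:key}
Let $D$ be a disc. One can write $f=H^p(1+\lambda^pB)$, with $H,B\in\Kb(x)^\times$, so that one of the following holds:
\begin{enumerate}
\item[(a)] $v_D(B)\ge0$;
\item[(b)] $v_D(B)<0$, $v_D(1+\lambda^pB)=0$, and $\tilde B$ is not a $p$-th power.
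\end{enumerate}
For any expression of type \textup{(a)} we have $\tau(D)\le0$. For any expression of type \textup{(b)} we have $\tau(D)=-v_D(B)>0$.
\end{proposition}

\begin{proof}
Choose $z\in D$ whose class contains no root of $f$, and put $X=(x-z)/\rho$ with $v(\rho)=d_D$. Then $u=f/f(z)$ lies in $\cO_{\Kb}[X]$ and $u(0)=1$. Write $u=h^p+\lambda^pA$ as in Lemma~\ref{lem:decomp}, and take
\begin{equation}\label{eq:HB}
H=f(z)^{1/p}\,h,\qquad B=A/h^p .
\end{equation}
We have $v_D(u)=v_D(h)=0$. Also $A\ne0$, as $f$ is not a $p$-th power. The polynomial $\tilde A$ is non-zero and $p$-free, so $\tilde B$ is not a $p$-th power. Hence (a) or (b) holds.

To compute $\tau(D)$ we expand around a generic point of $D$. Let $M$ be an algebraic closure of $\Kb(\xi)$, valued so that $v(\varphi(\xi))=v_D(\varphi)$ for all $\varphi\in\Kb(x)$. For $\varphi\neq0$,
\begin{equation}\label{eq:generic}
\varphi(\xi+\rho X)/\varphi(\xi)\in1+X\cO[[X]],
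\end{equation}
as one checks for linear $\varphi$. The coefficient of $X$ has valuation $v_D(\rho\varphi'/\varphi)$. It is therefore a unit exactly when $\tilde\varphi$ has non-zero derivative, that is, when $\tilde\varphi$ is not a $p$-th power.

For $\theta\in\cO$ non-zero, let $u(X)=f(\xi+\rho\theta X)/f(\xi)\in\cO[X]$. The coefficient of $X^N$ in $F=u^{1/p}$ is $F_N=c_N(\xi)(\rho\theta)^N$, so
\begin{equation}\label{eq:FN}
v(F_N)-v(\lambda)=N\big(v(\theta)-\tau(D)\big).
\end{equation}
Moreover $u=h_1^p(1+\lambda^pB_1)$, where
\[
h_1=\frac{H(\xi+\rho\theta X)}{H(\xi)},\qquad B_1=\frac{B(\xi+\rho\theta X)-B(\xi)}{1+\lambda^pB(\xi)} .
\]

In case (a), take $\theta=1$. By \eqref{eq:generic}, $h_1$ and $B_1$ are integral, and hence so is $F=h_1(1+\lambda\Phi^{-1}(B_1))$. Parts (2) and (1) of Lemma~\ref{lem:root} give $v(F_N)\ge v(\lambda)$. By \eqref{eq:FN}, $\tau(D)\le0$.

In case (b), take $v(\theta)=-v_D(B)>0$. By \eqref{eq:generic}, $h_1$ is restricted and $\bar h_1=1$. The coefficient of $X^i$ in $B_1$ has valuation at least $(i-1)v(\theta)$, with equality for $i=1$. Lemma~\ref{lem:root}(3) gives $v(F_N)=v(\lambda)$. By \eqref{eq:FN}, $\tau(D)=v(\theta)$.
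\end{proof}

\subsection{The reduction above a disc}

Let $Y_D$ be the normalisation of $X_D$ in the product of the residue fields of the extensions of $v_D$ to $\Kb(C)$. It is a smooth projective curve over $k$, possibly disconnected. It carries commuting actions of $\mu_p$ and of the stabiliser of $D$ in $G_K$. We write $Y_D(\infty)$ for its set of points above $\infty\in X_D$.

Recall that a cover $w^p-w=\bar B$ is totally ramified above a pole of $\bar B$ of order $m$ prime to $p$. We call $m$ the \emph{conductor} at that point. The point $Q$ above it satisfies $i_Q(\zeta)=m+1$ for every non-trivial deck transformation $\zeta$.

\begin{theorem}\label{thm:red}
If $\tau(D)>0$, then $Y_D\to X_D$ is purely inseparable of degree $p$. If $\tau(D)\le0$, it is a generically \'etale Galois cover with group $\mu_p$, possibly trivial. It is unramified if $\tau(D)<0$. If $\tau(D)=0$, its branch points are
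\begin{itemize}
\item the classes $\fb$ with $q(\fb)>1$, with conductor $q(\fb)-1$;
\item the point $\infty$ if $q(D)<1$, with conductor $1-q(D)$.
\end{itemize}
\end{theorem}

\begin{proof}
Write $f=H^p(1+\lambda^pB)$ as in Proposition~\ref{prop:key}.

\textbf{Case 1:} $\tau(D)>0$, so that (b) holds. Choose $\varpi\in\Kb$ with $p\,v(\varpi)=v_D(\lambda^pB)$. Then $0\le v(\varpi)<v(\lambda)$. The function $w=(y/H-1)/\varpi$ satisfies
\[
w^p+\sum_{0<i<p}\binom pi\varpi^{i-p}w^i=\lambda^pB/\varpi^p .
\]
The coefficients in the sum have valuation at least $v(p)-(p-1)v(\varpi)>0$. So $\bar w^p$ represents $\tilde B$, which is not a $p$-th power.

\textbf{Case 2:} $\tau(D)\le0$, so that (a) holds. The function $w=(y/H-1)/\lambda$ satisfies $\Phi(w)=B$. This equation has separable reduction, so $Y_D$ is the cover $w^p-w=\bar B$. A root of unity $\zeta\neq1$ acts by adding to $w$ the reduction of the unit $(\zeta-1)/\lambda$.

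Fix $P\in X_D$. If $v_D(E)\ge0$, then replacing $H$ by $H(1+\lambda E)$ replaces $\bar B$ by $\bar B-\bar E^p+\bar E$. We may thus assume that $\bar B$ is either regular at $P$ or has a pole there of order $m$ prime to $p$. Now apply \eqref{eq:slope} to $B$, for small $t>0$.

If $\bar B$ is regular at $P$, then $P$ is unramified and our expression for $f$ has type (a) on $D_P(t)$. So $\tau(D_P(t))\le0$. Otherwise $P$ has conductor $m$. On $D_P(t)$ the function $B$ then has valuation $-mt$ and reduces to a monomial of degree $\pm m$. The expression has type (b) there, so $\tau(D_P(t))=mt$. Comparing with Lemma~\ref{lem:tau} gives the result.
\end{proof}

\begin{corollary}\label{cor:red}
Let $D$ be a disc.
\begin{enumerate}
\item If $D$ is not critical, then every component of $Y_D$ has genus $0$, and the map $Y_D(\infty)\to\pi_0(Y_D)$ is bijective.
\item If $D$ is critical, then $Y_D$ is connected, and it is unramified above $\infty$ exactly when $D$ is toric. The conductors $m_P$ of the branch points satisfy
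\[
\sum_P(m_P+1)=m_D+2-2b_D,\qquad\text{and}\qquad 2g(Y_D)=(p-1)(m_D-2b_D).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Conductors are positive integers. So if $\tau(D)=0$ and $q(D)<1$, then $q(D)\le0$. For a non-critical disc, the cover is therefore inseparable, or unramified and hence trivial, or branched only at $\infty$ with conductor $1$. Both parts now follow from Theorem~\ref{thm:red} and the Riemann--Hurwitz formula.
\end{proof}

\subsection{The character $\eps_D$}

\begin{lemma}\label{lem:eps}
In the situation of Definition~\ref{def:fields}, condition \eqref{eq:eps} defines a character $\eps_D\colon G_{K_D}\to\mu_p$. Each $\sigma\in J_D$ acts on $Y_D$ as $\eps_D(\sigma)$. The extension $L_D/K_D$ is unramified if and only if $J_D$ acts trivially on $Y_D$.
\end{lemma}

\begin{proof}
Use the expression \eqref{eq:HB}, with $f(z)^{1/p}=y_0$. It has type (a) because $\tau(D)\le0$, so $A$ is integral. By Lemma~\ref{lem:root}(1), the series $F(x)=\sum_ic_i(z)(x-z)^i$ converges on the class $\fb$ of $z$, and its values there are units. The points of $C$ above $\fb$ are the points $(x,\zeta y_0F(x))$ with $x\in\fb$ and $\zeta\in\mu_p$.

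Consider the normalisation of $\mathrm{Spec}\,\cO_{\Kb}[X]$ in $\Kb(C)$. Near the point $X=0$ of the special fibre it is given by the \'etale equation $\Phi(w)=A/h^p$. By Lemma~\ref{lem:root}(1), every point $(x,y_0F(x))$ with $x\in\fb$ specialises to the point $Q\in Y_D$ given by $X=w=0$. Hence $(x,\zeta y_0F(x))$ specialises to $\zeta Q$.

For $\sigma\in G_{K_D}$ there is a unique $\zeta\in\mu_p$ with $\sigma y_0=\zeta y_0F(\sigma z)$. The terms of $F(\sigma z)$ of index $i\ge N$ have valuation greater than $v(\lambda)$, again by Lemma~\ref{lem:root}(1). Distinct elements of $\mu_p$ differ by an element of valuation $v(\lambda)$. So $\zeta$ is the unique solution of \eqref{eq:eps}. Specialisation is Galois equivariant, and therefore $\sigma Q=\eps_D(\sigma)Q$. This shows that $\eps_D$ is a character.

An element of $J_D$ acts trivially on $X_D$ and commutes with $\mu_p$. It thus acts on $Y_D$ as an element of $\mu_p$, which is determined by its effect on $Q$. Finally, $J_D$ has index prime to $p$ in $I_{K_D}$, so $\eps_D$ is unramified if and only if it is trivial on $J_D$.
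\end{proof}

In particular, the restriction of $\eps_D$ to $J_D$ does not depend on the choice of $z$.

\section{Conductor exponents}\label{sec:cond}

\subsection{Decomposition of the Tate module}

For a finite set $S$ with an action of $\mu_p$, put $[S]=\Q_\ell[S]/\Q_\ell[S]^{\mu_p}$. For a critical disc $D$, let $\Theta_D=[Y_D(\infty)]$. It has dimension $(p-1)b_D$. Let $\Theta_\infty=[C(\infty)]$, where $C(\infty)$ is the set of points of $C$ above $x=\infty$. If $b_\infty=1$ these points correspond to the $p$-th roots of $c$, and otherwise there is only one. Hence
\begin{equation}\label{eq:inf}
\Tr(\sigma\mid\Theta_\infty)=b_\infty\langle\sigma(c^{1/p})/c^{1/p}\rangle .
\end{equation}

\begin{proposition}\label{prop:dec}
For a suitable model as in Theorem~\ref{thm:groth}, there are $G_K$-equivariant isomorphisms
\[
V_{\rm ab}\simeq\bigoplus_{D\ \mathrm{critical}}V_\ell(Y_D),\qquad
H_1\oplus\Theta_\infty\simeq\bigoplus_{D\ \mathrm{critical}}\Theta_D .
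\]
Moreover, $\Theta_D^{I_D}$ has dimension $p-1$ if $D\in W$, and is zero otherwise.
\end{proposition}

\begin{proof}
Choose a finite $G_K$-stable set $S\subset\PP^1(\Kb)$ with at least three elements. We require it to contain $\infty$, and also two points from different classes of each critical disc and of each $D^+$. Over a finite Galois extension $L/K$, the curve $C$ marked with the preimage of $S$ has a stable model. Enlarge $L$ so that every node has even thickness, and let $\mathcal Y$ be the minimal resolution of this model. Then $\mathcal Y$ is semistable, $G_K\times\mu_p$ acts on it, and no group element reverses an edge of $\Upsilon$.

The quotient $\mathcal X=\mathcal Y/\mu_p$ is a semistable model of $\PP^1$ \cite[Proposition 10.3.48]{Liu}. Its dual graph is the tree $\mathcal T=\Upsilon/\mu_p$. The vertices of $\mathcal T$ are discs $D$, with components $X_D$, and the normalised components of $\mathcal Y$ above $X_D$ form $Y_D$. The points of $S$ specialise to distinct smooth points of $\mathcal X$. Hence the critical discs and the discs $D^+$ are vertices of $\mathcal T$. Corollary~\ref{cor:red}(1) now gives the first isomorphism.

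Let $D_0$ be the vertex to which $\infty$ specialises, and orient all edges towards it. The group $G_K\times\mu_p$ preserves this orientation. For $D\ne D_0$, the edge leaving $D$ is the point $\infty\in X_D$, and the edges of $\Upsilon$ above it are indexed by $Y_D(\infty)$. The vertices of $\Upsilon$ above $D$ are indexed by $\pi_0(Y_D)$. Specialisation identifies $C(\infty)$ with $Y_{D_0}(\infty)$.

Since $\mathcal T$ is a tree, $H_1$ has no $\mu_p$-invariants. Since $\Upsilon$ is connected, $\mu_p$ acts trivially on $H_0(\Upsilon,\Q_\ell)$. Dividing the chain complex of $\Upsilon$ by its $\mu_p$-invariants thus gives an exact sequence
\[
0\to H_1\to\bigoplus_{D\ne D_0}[Y_D(\infty)]\to\bigoplus_D[\pi_0(Y_D)]\to0 .
\]
So, as virtual representations of a finite quotient of $G_K$,
\[
H_1+\Theta_\infty=\sum_{D\in\mathcal T}\big([Y_D(\infty)]-[\pi_0(Y_D)]\big).
\]
By Corollary~\ref{cor:red}, the summand is $\Theta_D$ if $D$ is critical and $0$ otherwise. This proves the second isomorphism.

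Finally, let $D$ be toric, and let $D\subsetneq D'\subset D^+$. The disc $D'$ has charge $q(D)\ge1$, all of it in one class, and $\tau(D')=(1-q(D))(d_D-d_{D'})$. By Theorem~\ref{thm:red}, $Y_{D'}\to X_{D'}$ is unramified, and hence trivial. Consider the path in $\mathcal T$ from $D$ to $D^+$, with the endpoint $D$ removed. Its preimage in $\Upsilon$ consists of $p$ disjoint paths, and these identify $Y_D(\infty)$ with $\pi_0(Y_{D^+})$.

We have $I_D=I_{D^+}$, because the two discs meet $\cR\cup\cZ$ in the same non-empty set. This group acts on $\pi_0(Y_{D^+})$ through $\mu_p$. It fixes the class of $D^+$ that contains $D$, so it contains $J_{D^+}$ with index prime to $p$. By Lemma~\ref{lem:eps}, the action is trivial exactly when $D\in W$. Otherwise it is transitive, and then $\Theta_D^{I_D}=0$.
\end{proof}

\subsection{The character of inertia}

For a critical disc $D$, put $M_D=V_\ell(Y_D)\oplus\Theta_D\oplus\Theta_D$.

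\begin{proposition}\label{prop:local}
For $\sigma\in I_D$ we have $\Tr(\sigma\mid M_D)=t_D(\sigma)$.
\end{proposition}

\begin{proof}
The automorphism $\sigma$ of $Y_D$ commutes with $\mu_p$. So on any unramified fibre that it preserves, it acts as an element of $\mu_p$.

\textbf{Case 1:} $\sigma$ fixes every class. By Lemma~\ref{lem:eps} it acts as $\eps_D(\sigma)$. If $\eps_D(\sigma)=1$, the trace is $\dim M_D=(p-1)m_D$. Otherwise \eqref{eq:lef} and Corollary~\ref{cor:red} show that the trace is $2-\sum_P(m_P+1)-2b_D=-m_D$.

\textbf{Case 2:} $\sigma$ fixes no class. It acts on $X_D$ as a translation $\bar\sigma$, whose only fixed point is $\infty$, with $i_\infty(\bar\sigma)=2$.

Suppose that $D$ is toric and that $\sigma$ acts on $Y_D(\infty)$ as $\zeta$. Then $\sigma$ has $1+\langle\zeta\rangle$ fixed points on $Y_D$, each with $i_Q(\sigma)=2$. Its trace on $V_\ell(Y_D)$ is $-2\langle\zeta\rangle$, and its trace on $\Theta_D$ is $\langle\zeta\rangle$. The total is $0$.

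Suppose that $D$ is not toric, and let $Q$ be the unique point above $\infty$. By \cite[Chapter IV, Proposition 3]{Ser},
\[
2=i_\infty(\bar\sigma)=\frac1p\sum_{\zeta\in\mu_p}i_Q(\zeta\sigma).
\]
Each $\zeta\sigma$ has $p$-power order on $Y_D$, so each summand is at least $2$. Hence $i_Q(\sigma)=2$, and the trace is $0$ by \eqref{eq:lef}.

\textbf{Case 3:} $\sigma$ fixes exactly one class $\fb$, and has order $n$ prime to $p$ on $X_D$. Its fixed points on $X_D$ are $\fb$ and $\infty$. Let $\zeta\in\mu_p$ satisfy $\zeta^n=\eps_D(\sigma^n)$. Then $\sigma$ acts as $\zeta$ on each unramified fibre above these two points. Such a fibre contains $1+\langle\zeta\rangle$ fixed points, and a ramified fibre contains one.

At each fixed point $Q$, the action of $\sigma$ on the tangent space is non-trivial, because this is so on $X_D$. Thus $i_Q(\sigma)=1$. By Theorem~\ref{thm:red}, exactly $1-o+b_D$ of the two fibres are unramified. The trace is therefore
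\[
-(1-o+b_D)\langle\zeta\rangle+2b_D\langle\zeta\rangle=(b_D+o-1)\langle\eps_D(\sigma^n)\rangle.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
By \eqref{eq:groth} and Proposition~\ref{prop:dec},
\[
\Tr(\sigma\mid V_\ell(C))=\sum_{\sigma D=D}\Tr(\sigma\mid M_D)-2\Tr(\sigma\mid\Theta_\infty),
\]
where $D$ runs over critical discs. Now apply Proposition~\ref{prop:local} and \eqref{eq:inf}. The potential toric rank is $\dim H_1$, which is given by Proposition~\ref{prop:dec}.
\end{proof}

Taking $\sigma=1$ gives the identity
\begin{equation}\label{eq:count}
2g=(p-1)\Big(\sum_{D\ \mathrm{critical}}m_D-2b_\infty\Big).
\end{equation}

\subsection{The wild and tame parts}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Take a finite Galois extension of $K$ over which $\Jac C$ is semistable, and which contains $c^{1/p}$ and all the fields $L_D$. An element of wild inertia fixes every class of $D$ as soon as it fixes one, and this happens exactly when it fixes $K_D$. By Theorem~\ref{thm:trace}, the character of $V_\ell(C)$ on wild inertia is therefore
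\[
\sum_{D\ \mathrm{critical}}m_D\,(p\,\mathbf 1_{L_D}-\mathbf 1_{K_D})-2b_\infty\,(p\,\mathbf 1_{K(c^{1/p})}-\mathbf 1_K).
\]
Apply $\Sw$, and use \eqref{eq:s} together with $s(K)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
By \eqref{eq:groth} and Proposition~\ref{prop:dec},
\begin{align*}
\dim V_\ell(C)^{I_K}&=\sum_D\big(\dim M_D^{I_D}-\dim\Theta_D^{I_D}\big)-\dim\Theta_\infty^{I_K}\\
&=\sum_D\dim M_D^{I_D}-(p-1)\big(\#(W/I_K)+\eta\big),
\end{align*}
where $D$ runs over the critical discs modulo $I_K$. If $D\notin U$, then $J_D$ acts on $M_D$ through the whole of $\mu_p$, by Lemma~\ref{lem:eps}. As $M_D$ has no $\mu_p$-invariants, $M_D^{I_D}=0$.

Let $D\in U$. Then $I_D$ acts on $M_D$ through $\Gamma=I_D/J_D$, a group of $a_Dn_D$ affine maps of $X_D$. It consists of the identity, $a_D-1$ non-trivial translations, and $a_D(n_D-1)$ maps that fix exactly one class. If $n_D>1$, an element of order $n_D$ fixes a class whose orbit has length $a_D$. The stabilisers of the classes in this orbit account for all the maps of the last kind. All other orbits thus have length $a_Dn_D$. The classes of charge $>1$ form a $\Gamma$-stable set, so they include the short orbit exactly when $o_D=1$. Averaging Proposition~\ref{prop:local} over $\Gamma$ gives
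\[
\dim M_D^{I_D}=\frac{p-1}{a_Dn_D}\Big(m_D+a_D(n_D-1)(b_D+o_D-1)\Big)=(p-1)\kappa_D.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:zeta}
Suppose that $p$ is odd and $\mu_p\not\subset K$. Let $K'=K(\mu_p)$, and let $e$ be its ramification index over $K$. This extension is tame, so $\nw(C/K)=\nw(C/K')/e$. The group $I_K/I_{K'}$ permutes the non-trivial characters of $\mu_p$ freely, and $V_\ell(C)^{\mu_p}=0$. Hence $2g-\nt(C/K)=(2g-\nt(C/K'))/e$. The theorems therefore give the conductor exponent over every $p$-adic field.
\end{remark}

\section{Examples and further families}\label{sec:other}

\subsection{Two examples over $\Q_2$}

\begin{example}
Let $C\colon y^2=x^5+2x$ and $N=4$. Example~\ref{ex:small} gives $128f^4c_4=-5(x^8-28x^4+4)^2$. So $\cZ$ consists of the eight points $i^j(1\pm\sqrt3)/\alpha$, where $\alpha^4=2$, each of charge $-\frac12$. Drawing points of $\cR$ as $\bullet$ and points of $\cZ$ as $\circ$, with absolute depths as subscripts, the picture is
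\[
\Big(\ \bullet\ \ \big(\ (\bullet\,\bullet)_{5/4}\ \ (\bullet\,\bullet)_{5/4}\ \ ({\circ}\,{\circ}\,{\circ}\,{\circ})_{5/4}\ \ ({\circ}\,{\circ}\,{\circ}\,{\circ})_{5/4}\ \big)_{3/4}\ \Big)_{1/4}.
\]
On the outer cluster $\tau=2$. The cluster of depth $\frac34$ has charge $0$, so there $\tau=\frac32$. Each cluster of four points of $\cZ$ has charge $-2$, so there $\tau=\frac32-3\cdot\frac12=0$. These two clusters give the critical discs, each with $m_D=2$.

Take $z=(1+\sqrt3)/\alpha$. The points of $\cZ$ lie in distinct classes, so $K_D=\Q_2(z)$. Since $f(z)=4(1+\sqrt3)^2z$, we have $L_D=\Q_2(\sqrt z)$. We compute the discriminants over $\Q_2^{\rm unr}$, starting from $F=\Q_2^{\rm unr}(\zeta_8)$, whose discriminant has valuation $8$. Put $u=\alpha/(1-\zeta_8)$. Then $K_D$ becomes $F(u)$, and $u^2-1$ is a uniformiser of $F$. Likewise $z/(u-1)^2-1$ is a uniformiser of $F(u)$. Adjoining the square root of $1$ plus a uniformiser gives a ramified extension with discriminant $(4)$. So $K_D$ and $L_D$ are totally ramified of degrees $8$ and $16$, and their discriminants have valuations $24$ and $64$.

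Thus $s(K_D)=\frac{17}8$ and $s(L_D)=\frac{49}{16}$. The two discs are conjugate and $U=W=\emptyset$, so
\[
\nw=2\cdot2\cdot\Big(\frac{49}8-\frac{17}8\Big)=16,\qquad\nt=4 .
\]
The total, $20$, is the Brumer--Kramer upper bound \cite{BK} for abelian surfaces over $\Q_2$.
\end{example}

\begin{example}
Let $r\ge5$ be prime, and let $a,b$ be coprime integers with $ab$ even. Kraus's curve $C_r$, studied in \cite{ACKMM}, has the form
\[
y^2=x^r+\sum_{1\le j<r/2}\beta_j\,(ab)^jx^{r-2j}+b^r-a^r,\qquad\beta_j\in\Z .
\]
On $D=D(0,2/r)$, the $j$-th term of the sum has valuation at least $2+j(1-4/r)>2$. So $Y_D$ is $w^2-w=X^r$, and $D$ is critical with $m_D=r-1$. By \eqref{eq:count} it is the only critical disc. With $z=0$ we get $K_D=\Q_2$ and $L_D=\Q_2(\sqrt{b^r-a^r})$. Also $n_D=r$, $a_D=1$ and $\kappa_D=0$. The conductor exponent is therefore $r-1$ if $b^r-a^r\equiv1\pmod4$, and $2(r-1)$ otherwise. The first value agrees with \cite{BCDF}.
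\end{example}

\subsection{Superelliptic and trigonal curves}

For a finite $G_K$-set $S$, put $\omega(S)=\sum_{P\in S}s(K(P))$. By \eqref{eq:s}, this is the Swan conductor of the permutation representation on $S$.

Let $X^\circ$ be the complement of a finite set $S$ in a smooth projective geometrically connected curve $X/K$. The virtual character of wild inertia on $\sum(-1)^iH^i_c(X^\circ_{\Kb},\Q_\ell)$ is
\[
\chi(X^\circ)=2-\Tr(\,\cdot\mid V_\ell(X))-\Tr(\,\cdot\mid\Q_\ell[S]).
\]
It satisfies $\Sw(\chi(X^\circ))=-\nw(X/K)-\omega(S)$. It does not depend on $\ell\ne p$ \cite[Expos\'e IX, 4.3]{SGA}. The integral cohomology groups are torsion-free, so $\chi(X^\circ)$ is also the Brauer character of $\sum(-1)^iH^i_c(X^\circ_{\Kb},\F_\ell)$.

Together with Theorem~\ref{thm:wild}, the next proposition gives the wild conductors announced in the introduction. The comparison with the discriminant curve in (2) follows an idea of Spencer \cite{Spe}.

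\begin{proposition}
Let $K/\Q_p$ be a finite extension.
\begin{enumerate}
\item Let $n=pn'$ with $p\nmid n'$, and let $F\in K[x]$ be such that $C_n\colon y^n=F(x)$ is geometrically irreducible. Let $C_p$ be the curve $y^p=F(x)$. Write $S_n$ and $S_p$ for the sets of points of these curves above $\infty$ and the roots of $F$. Then
\[
\nw(C_n/K)=n'\big(\nw(C_p/K)+\omega(S_p)\big)-\omega(S_n).
\]
\item Let $p=2$, and let $\varphi\colon X\to\PP^1$ be a cover of degree $3$ over $K$ with geometric monodromy group $\mathfrak S_3$. Let $\Delta\in K(x)$ be its discriminant, let $C'$ be the curve $y^2=\Delta(x)$, and let $T\subset\PP^1(\Kb)$ be the set of totally ramified branch points. Then
\[
\nw(X/K)=\nw(C'/K)+2\,\omega(T).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Over $K^{\rm unr}$, the map $C_n\setminus S_n\to C_p\setminus S_p$ is a tower of \'etale cyclic covers of prime degrees $\ell\ne p$. For such a cover, the direct image of $\F_\ell$ is a successive extension of $\ell$ constant sheaves. So each step multiplies $\chi$ by $\ell$, and $\chi(C_n\setminus S_n)=n'\chi(C_p\setminus S_p)$. Now apply $\Sw$.

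(2) Let $\psi\colon C'\to\PP^1$ be the double cover, let $S$ be the branch locus of $\varphi$, and let $V=\PP^1\setminus S$. The permutation module of $\mathfrak S_3$ over $\F_3$ has composition factors $1$, $1$ and $\mathrm{sgn}$. Hence $\varphi_*\F_3$ and $\F_3\oplus\psi_*\F_3$ have the same composition factors on $V$. This gives $\chi(\varphi^{-1}V)=\chi(V)+\chi(\psi^{-1}V)$, and so
\[
\nw(X/K)+\omega(\varphi^{-1}S)=\omega(S)+\nw(C'/K)+\omega(\psi^{-1}S).
\]
Above a simple branch point $P$ there are two points of $X$ and one of $C'$, all defined over $K(P)$. Their contributions cancel against that of $P$. Above $P\in T$ there is one point of $X$. In a local parameter $t$ at $P$, the cover is given by $y^3=\alpha t$ with $\alpha\in K(P)^\times$, which has discriminant $-27\alpha^2t^2$. So the two points of $C'$ above $P$ are defined over the unramified extension $K(P)(\sqrt{-3})$. Such a point $P$ therefore contributes $s(K(P))$ to the left side and $3s(K(P))$ to the right side.
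\end{proof}

\end{document}
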